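\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Fat}{\mathcal F}
\newcommand{\Var}{\mathcal V}
\newcommand{\calL}{\mathcal L}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title[Fatou sets of $p$-harmonic functions]{Fatou Sets of $p$-Harmonic Functions:
The Half-Dimension Bound and Its Sharpness}
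\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35J92, 31B25; Secondary 28A78, 31C45, 35J94}
\keywords{Fatou theorem, $p$-harmonic function, infinity Laplacian,
Hausdorff dimension, nontangential variation}

\begin{document}

\begin{abstract}
For \(1<p\le\infty\), we prove that a bounded or positive \(p\)-harmonic
function in a \(C^1\) domain of \(\R^{n+1}\) has nontangential limits on a set
of Hausdorff dimension at least \(n/2\). Earlier results gave an unspecified
positive dimension depending on \(n\) and \(p<\infty\). The bound holds for all
translation-invariant equations of \(p\)-Laplace type, and in this class the
constant \(\frac12\) is optimal. For the \(p\)-Laplacian itself, no constant
above \(0.59\) works for all \(n\) and \(p\); in particular, Fatou's theorem
fails for \(\infty\)-harmonic functions in high dimensions. The lower bound
comes from comparing a solution with a translate of itself, and the examples
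from a Moran construction.
\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge1$, let $\Omega\subset\R^{n+1}$ be a $C^1$ domain, and let $u$ be
continuous in $\Omega$. For $\xi\in\partial\Omega$ and $A>1$, put
\[
\Gamma_A(\xi)=\{z\in\Omega:|z-\xi|\le A\dist(z,\partial\Omega)\}.
\]
The Fatou set $\Fat(u)$ consists of the points $\xi$ at which $u$ has a finite
limit within every $\Gamma_A(\xi)$. We write $\Var(u)$ for the set of points of
finite nontangential variation, that is, those $\xi$ for which
\begin{equation}\label{eq:variation}
\sum_{j\ge0}\osc\bigl\{u(z):z\in\Gamma_A(\xi),\
2^{-j-1}\le|z-\xi|\le2^{-j}\bigr\}<\infty
\qquad\text{for all }A>1.
\end{equation}
Consecutive shells overlap for large $j$, so $\Var(u)\subset\Fat(u)$. This paper
asks how small these sets can be when $u$ is a bounded $p$-harmonic function.

For $p=2$ the Fatou set has full measure, and in smooth domains the variation
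along the normal is finite on a set of dimension $n$ \cite{Bou93,MH16}. For
$2<p<\infty$, Wolff \cite{Wol07} constructed bounded $p$-harmonic functions in
the half-plane whose Fatou sets have length zero. Lewis \cite{Lew88} extended
this to $1<p<2$; see \cite{ALV20} for the disk. Wolff asked what remains of
Fatou's theorem when length is replaced by a finer measure. Manfredi and
Weitsman \cite{MW88} and Fabes, Garofalo, Mar\'in-Malave and Salsa
\cite{FGMS88} showed that $\dim_H\Fat(u)\ge\beta(n,p)>0$ for $1<p<\infty$.
Their constant comes from the theory of linear equations with measurable
coefficients, and the ellipticity needed there is lost as $p\to1$ or
$p\to\infty$. Reviewing Wolff's problems, Varpanen \cite[Section~8]{Var15}
notes that no estimate for $\beta(n,p)$ is known, even in the plane. Exact
values are available for discrete models on trees \cite{KW00,KLW03,DMR14}.

Our first result gives an explicit bound which does not depend on $p$. We call
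an equation \emph{admissible} if it is the infinity Laplace equation
$\calL u=\Delta_\infty u=\langle D^2u\,\nabla u,\nabla u\rangle=0$, or an
equation of $p$-Laplace type
\begin{equation}\label{eq:equation}
\calL u=\dive Df(\nabla u)=0,\qquad 1<p<\infty.
\end{equation}
Here $f\in C^2(\R^{n+1}\setminus\{0\})$ has positive definite Hessian and
satisfies $f(tq)=|t|^pf(q)$ for all real $t\ne0$. The choice $f(q)=|q|^p$ gives
the $p$-Laplacian.

\begin{theorem}\label{thm:main}
Let $u$ solve an admissible equation in a $C^1$ domain
$\Omega\subset\R^{n+1}$, and suppose that $u$ is bounded above or bounded below.
Then, for every nonempty relatively open set $\Sigma\subset\partial\Omega$,
\[
\dim_H\bigl(\Fat(u)\cap\Sigma\bigr)\ge
\dim_H\bigl(\Var(u)\cap\Sigma\bigr)\ge\frac n2 .
\]
\end{theorem}

Thus one may take $\beta(n,p)=n/2$ for every $1<p\le\infty$.

We next turn to upper bounds, in the half-space $\Hh=\R^n\times(0,\infty)$. The
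constant $\frac12$ in Theorem~\ref{thm:main} cannot be increased.

\begin{theorem}\label{thm:sharp}
Let $\eps>0$. For all sufficiently large $n$ there are an admissible equation
of the form \eqref{eq:equation} and a bounded solution $u$ in $\Hh$ such that
\[
\dim_H\Fat(u)\le\Bigl(\frac12+\eps\Bigr)n .
\]
\end{theorem}

The equation in Theorem~\ref{thm:sharp} is anisotropic. For the isotropic
equation the same construction gives a slightly larger constant.

\begin{theorem}\label{thm:isotropic}
There is an absolute constant $C$ such that, if $n\ge C$ and
$Cn\le p\le\infty$, then some bounded $p$-harmonic function $u$ in $\Hh$
satisfies $\dim_H\Fat(u)\le0.59\,n$.
\end{theorem}

Both examples fail to have even normal limits outside a set of the stated
dimension. We know of no earlier bound, in either direction, for $p=\infty$.

\subsection*{Ideas of the proofs and organization}
A set which meets all of its translates has box dimension at least $n/2$. The
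proof of Theorem~\ref{thm:main} uses a nonlinear form of this elementary fact.
Suppose that the boundary values of a solution $v$ are constant on cubes of
side $\eta$ and exceed $t$ only on a set of measure about $\eta^t$. For a
typical $\xi$ they satisfy
\[
v(x)+v(x+\xi)\le n+o(1).
\]
Since $n-v(\cdot+\xi)$ is also a solution, comparison suggests that
$v\le n/2+o(1)$ in the interior. The difficulty is to localize this comparison,
because differences of solutions satisfy a degenerate equation. We pass to an
extremal sequence, which converges to a constant, and for such sequences we
prove a local comparison principle.

By duality, the resulting inequality produces probability measures with at
least half the maximal entropy, on which a given solution almost satisfies the
sub-mean value inequality. The use of entropy and exponential sums here follows
the treatment of trees in \cite{KW00,KLW03}. These measures drive a Markov
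chain which descends to the boundary. Adding occasional moves in all directions
lets the chain control whole cones, in the spirit of Ancona's Fatou theorem on
hyperbolic graphs \cite{Anc88}.

For Theorems~\ref{thm:sharp} and~\ref{thm:isotropic} we glue translates of one
supersolution, defined in a cone, along a Moran set. The profile of this
supersolution determines the dimension.

Sections~\ref{sec:prelim}--\ref{sec:chain} prove Theorem~\ref{thm:main}.
Sections~\ref{sec:moran}--\ref{sec:examples} contain the examples and use only
the standard facts listed at the start of Section~\ref{sec:prelim}.

\subsection*{Notation and conventions}
Points of $\R^{n+1}$ are written $z=(x,y)$ with $x\in\R^n$. The Euclidean norm
is $|\cdot|$, and $\|\cdot\|$ is the maximum norm on $\R^n$. We put
$P_r=(-r,r)^n\times(0,r)$ and call $[-r,r]^n\times\{0\}$ its base. Solutions are
continuous weak solutions if $p<\infty$ and viscosity solutions if $p=\infty$.
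A subsolution is a continuous function which satisfies the comparison principle
with solutions, and a supersolution is the negative of a subsolution. The
constants $c,C>0$ may depend on $n$ and on the equation unless we say otherwise.

\section{Preliminaries and a comparison principle for boundary layers}
\label{sec:prelim}

Fix an admissible equation. Its solutions are preserved by translations,
dilations, and the maps $u\mapsto au+b$ with $a,b\in\R$. We use the following
standard facts; see \cite[Chapters~3, 6 and~7]{HKM06} and \cite{Tol84} for
$p<\infty$, and \cite{Jen93,ACJ04} for $p=\infty$.

\begin{enumerate}
\item Nonnegative solutions satisfy Harnack's inequality. Solutions are locally
Lipschitz, with $|\nabla u|\le Cr^{-1}\osc_{B(z,r)}u$ in $B(z,r/2)$. Locally
uniform limits of solutions are solutions.
\item The Dirichlet problem with continuous data is solvable in rectangular
boxes. If a subsolution lies below a supersolution on the boundary of a bounded
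open set, and both are continuous on the closure, then it lies below it inside.
\item Being a supersolution is a local property. A continuous infimum of
supersolutions is a supersolution. A $C^2$ function $w$ with $\nabla w\ne0$ and
$\calL w\le0$ is a supersolution.
\end{enumerate}

The goal of this section is the following statement. No uniform modulus of
continuity on the base is assumed in it.

\begin{proposition}\label{prop:layer}
Let $u_j,w_j$ be uniformly bounded solutions in $P_3$, continuous on
$\overline{P_3}$, with $u_j\le w_j$ on the base. If $u_j\to a$ and $w_j\to b$
locally uniformly in $P_3$, where $a$ and $b$ are constants, then $a\le b$.
\end{proposition}

We may assume that $|u_j|,|w_j|\le1$.

\begin{proof}[Proof for $p<\infty$]
Suppose that $a-b=3d>0$. Fix $j$, and put $h=u_j-w_j$,
$F=Df(\nabla u_j)-Df(\nabla w_j)$ and $m=\max\{p,2\}$. In $P_2$ we have
$|\nabla u_j|+|\nabla w_j|\le C/y$. The inequality
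$(Df(q)-Df(q'))\cdot(q-q')\ge c(|q|+|q'|)^{p-2}|q-q'|^2$ therefore gives
\begin{equation}\label{eq:structure}
|F|\le Cy^{1-p},\qquad F\cdot\nabla h\ge c\,y^{m-p}|\nabla h|^m
\qquad\text{in }P_2.
\end{equation}
For $k\ge0$ set $r_k=2-2^{-k}$, $t_k=d(1+2^{-k})$, and
\[
J_k=\int_{P_{r_k}\cap\{h>t_k\}}y^{-p}\,dz .
\]
The set $\{h\ge d\}$ has positive distance from the base, so
$\sup_kJ_k<\infty$.

Let $\chi=\min\{(h-t_{k+1})_+,\,t_k-t_{k+1}\}$. Choose a cutoff
$0\le\zeta\le1$ which equals $1$ on $P_{r_k}$, vanishes near the top and sides of
$P_{r_{k+1}}$, and satisfies $|\nabla\zeta|\le C2^k$. Then $\zeta\chi$ has
compact support in $P_{r_{k+1}}$. Testing $\dive F=0$ with it, and using
\eqref{eq:structure} and H\"older's inequality, we obtain
\[
\int_{P_{r_k}}y^{m-p}|\nabla\chi|^m\,dz
\le C2^k\int_{P_{r_{k+1}}\cap\{h>t_{k+1}\}}y^{1-p}\,dz
\le C2^kJ_{k+1}^{1-1/p}.
\]
Since $p>1$ and $\chi$ vanishes near the base, Hardy's inequality on vertical
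segments bounds the left side from below by
$c\int_{P_{r_k}}y^{-p}\chi^m\,dz\ge c\,(d2^{-k-1})^mJ_k$. Hence
\[
J_k\le C^{k+1}J_{k+1}^{1-1/p},
\]
with $C$ depending on $d$ but not on $j$ or $k$. The series
$\sum_k(k+1)(1-1/p)^k$ converges, so iteration bounds $J_0$ independently of
$j$. But every compact subset of $P_1$ lies in $\{u_j-w_j>2d\}$ for large $j$,
and $\int_{P_1}y^{-p}\,dz=\infty$. This is a contradiction.
\end{proof}

For $p=\infty$ we need a localization estimate. Its proof uses the finite
differences of Armstrong and Smart, together with a version of Jensen's device
for removing small slopes; compare \cite{Jen93,CGW07,PSSW09,AS12}.

\begin{lemma}\label{lem:infinity}
Let $\varrho$ be sufficiently large, and let $u,w$ be $\infty$-harmonic in
$\{|z|<2\varrho,\ y>-1\}$ with $|u|,|w|\le1$. Then
\[
(u-w)(0,1)\le\max_{|x|\le\varrho}(u-w)(x,0)+C\varrho^{-1/4}.
\]
\end{lemma}

\begin{proof}
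Put $h=(64/\varrho)^{1/4}$, $\sigma=h^2$ and $G=\{|z|<\varrho,\ y>0\}$. Write
$B_z$ for the closed ball of radius $h$ about $z$, and set
\[
S^+\phi(z)=\sup_{B_z}\phi-\phi(z),\qquad
S^-\phi(z)=\phi(z)-\inf_{B_z}\phi .
\]
On $G'=\bigcup_{z\in G}B_z$ define $U(z)=\max_{B_z}u$ and $W(z)=\min_{B_z}w$.
By \cite[Lemma~5]{AS10},
\begin{equation}\label{eq:AS}
S^-U\le S^+U,\qquad S^+W\le S^-W\qquad\text{in }G.
\end{equation}

Call $z$ \emph{flat} if $z\in G$ and $S^+U(z)<\sigma$. For $z\in G'$ put
$\widetilde U(z)=\sup\{U(z_k)-k\sigma\}$. The supremum is over chains
$z=z_0,\dots,z_k$ with $k\ge0$ and $z_{i+1}\in B_{z_i}$, in which $z_k$ is the
first point that is not flat. Clearly $\widetilde U\le U$, with equality at
points that are not flat. Using a vertical chain and \eqref{eq:AS}, we see that
$\widetilde U$ is bounded and that $\widetilde U(0,1)\ge u(0,1)-4h$. We claim that
\begin{equation}\label{eq:slope}
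S^+\widetilde U\ge\max\{\sigma,S^-\widetilde U\}\qquad\text{in }G.
\end{equation}

If $z$ is flat, then $S^+\widetilde U(z)=\sigma$ by definition. Moreover,
$\widetilde U(z')\ge\widetilde U(z)-\sigma$ for all $z'\in B_z$. For flat $z'$
this follows by starting a chain with the step from $z'$ to $z$. For other $z'$
it follows from $U(z')\ge U(z)-\sigma$.

If $z\in G$ is not flat, put $s=S^+U(z)\ge\sigma$, and let $z^+$ maximize $U$ on
$B_z$. Either $z^+\notin G$, or $S^+U(z^+)\ge S^-U(z^+)\ge s$. So $z^+$ is not
flat, and $S^+\widetilde U(z)\ge s$. For $z'\in B_z$ we have
$\widetilde U(z')\ge U(z)-\sigma$ if $z'$ is flat, and
$\widetilde U(z')=U(z')\ge U(z)-s$ otherwise. This proves \eqref{eq:slope}.

Now let $\Phi(t)=(e^{ht}-1)/h$ and
$g=\Phi(\widetilde U)-W-8|z|/\varrho$. Since $\Phi(t)\ge t$,
\[
g(0,1)\ge(u-w)(0,1)-4h-8/\varrho\ge-3 .
\]
Suppose that $z\in G$ and $g(z)\ge-3$. Put $t=\widetilde U(z)$ and
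$s=S^+\widetilde U(z)$. Then $e^{ht}\ge1-4h\ge\frac12$, and by \eqref{eq:slope}
\[
\sup_{B_z}\Phi(\widetilde U)+\inf_{B_z}\Phi(\widetilde U)-2\Phi(t)
\ge\Phi(t+s)+\Phi(t-s)-2\Phi(t)\ge e^{ht}hs^2\ge\tfrac12h^5 .
\]
For bounded functions, $\sup(\phi-W)$ is at least both $\sup\phi-\sup W$ and
$\inf\phi-\inf W$. Averaging these two bounds and using \eqref{eq:AS}, we get
\[
\sup_{B_z}g\ge g(z)+\tfrac14h^5-8h/\varrho=g(z)+\tfrac18h^5 .
\]
As $g$ is bounded, finitely many such steps lead from $(0,1)$ to a point
$z^*=(x^*,y^*)\in G'\setminus G$ with $g(z^*)\ge g(0,1)$. If $|z^*|\ge\varrho$,
then $g(z^*)\le2+h-8<-3$, which is impossible. Hence $|x^*|\le\varrho$ and
$-h\le y^*\le0$. The interior Lipschitz bound now gives
$g(z^*)\le(u-w)(x^*,0)+Ch$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layer} for $p=\infty$]
Rescale Lemma~\ref{lem:infinity} by $2^{-k-1}$ and take $\varrho=2^{k/2}$. For
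$|x|\le1$ and all large $k$, independently of $j$,
\[
(u_j-w_j)(x,2^{-k})\le\max_{|x'-x|\le2^{-k/2}}(u_j-w_j)(x',2^{-k-1})+C2^{-k/8}.
\]
Iterating from $k=k_0$ and using continuity up to the base, we obtain
$(u_j-w_j)(0,2^{-k_0})\le C2^{-k_0/8}$. Let $j\to\infty$ and then
$k_0\to\infty$.
\end{proof}

\section{The half-dimension inequality}\label{sec:half}

Fix $\Lambda>0$. We call a sequence $(v_j)$ \emph{sparse} if there are
$R_j\to\infty$ and $\eta_j\to0$ with the following properties. Each $v_j$ is a
solution in $P_{R_j}$, continuous on the closure, with $0\le v_j\le\Lambda$; and
for every $r>0$,
\begin{equation}\label{eq:sparse}
\int_{\|x\|<r}\eta_j^{-v_j^*(x)}\,dx\le\eta_j^{-o(1)}\quad(j\to\infty),
\qquad
v_j^*(x)=\max_{\|x'-x\|\le\eta_j}v_j(x',0).
\end{equation}

\begin{lemma}\label{lem:sparse}
If $v$ is the locally uniform limit in $\Hh$ of a sparse sequence, then
$v\le n/2$.
\end{lemma}

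\begin{proof}
Let $\mathcal K$ be the set of all such limits. It is invariant under horizontal
translations. It is also invariant under dilations, since multiplying $\eta_j$
by a fixed constant changes the integral in \eqref{eq:sparse} by a bounded
factor.

The set $\mathcal K$ is closed under locally uniform convergence. Indeed, let
$v^{(i)}\in\mathcal K$ converge to $v$. From a sparse sequence for $v^{(i)}$,
choose a term with $R>2i$ and $\eta<1/i$ which is within $1/i$ of $v^{(i)}$ on
$[-i,i]^n\times[1/i,i]$, and whose integral over $\|x\|<i$ is at most
$\eta^{-1/i}$. These terms form a sparse sequence converging to $v$.

Put $\beta=\sup\{v(z):v\in\mathcal K,\ z\in\Hh\}$. By invariance and compactness,
some $v\in\mathcal K$ has $v(0,1)=\beta$. Harnack's inequality for $\beta-v$
shows that $v\equiv\beta$. Thus there is a sparse sequence $(v_j)$ converging
to the constant $\beta$.

By Fubini's theorem and \eqref{eq:sparse},
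\[
\int_{\|\xi\|<1}\int_{\|x\|<4}\eta_j^{-v_j^*(x)-v_j^*(x+\xi)}\,dx\,d\xi
\le\Bigl(\int_{\|x\|<5}\eta_j^{-v_j^*(x)}\,dx\Bigr)^2\le\eta_j^{-o(1)} .
\]
Choose $\xi_j$ with $\|\xi_j\|<1$ for which the inner integral is at most
$\eta_j^{-o(1)}$. For $\|x_0\|\le3$, restrict this integral to the cube
$\|x-x_0\|\le\eta_j$. We find numbers $\eps_j\to0$, independent of $x_0$, such that
\[
v_j(x_0,0)+v_j(x_0+\xi_j,0)\le n+\eps_j .
\]
Apply Proposition~\ref{prop:layer} to $u_j=v_j$ and
$w_j(x,y)=n+\eps_j-v_j(x+\xi_j,y)$. The limits are $\beta$ and $n-\beta$, so
$\beta\le n-\beta$.
\end{proof}

Let $R\ge8$ and $1/\eta\ge32$ be integers, and put
\[
D=(-R,R)^n\times(\eta,R),\qquad N=\log\frac1\eta,\qquad M=(2R/\eta)^n .
\]
Let $\calQ$ be the family of $M$ closed cubes of side $\eta$ which tile the
bottom face of $D$.

\begin{proposition}\label{prop:half}
Given $\Lambda,\eps>0$, there is $R$ such that the following holds for all
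sufficiently small $\eta$. If $v\le\Lambda$ is a solution in $D$, continuous on
$\overline D$, and
\[
\sum_{Q\in\calQ}e^{N\max_Qv}\le M,
\]
then $v(0,1)\le n/2+\eps$.
\end{proposition}

\begin{proof}
Otherwise, for each $R=j\ge8$ there is a counterexample $v$ with
$\eta=\eta_j\le j^{-j}$. Let $\hat v_j\ge v$ solve the Dirichlet problem in $D$
with data $v_+$, and put $v_j(x,y)=\hat v_j(x,y+\eta_j)$. Then
$0\le v_j\le\Lambda$ in $P_{j-1}$, and
\[
\int_{\|x\|<j-2}\eta_j^{-v_j^*}\,dx
\le(3\eta_j)^n\sum_{Q}\bigl(1+e^{N\max_Qv}\bigr)\le2(6j)^n\le\eta_j^{-o(1)} .
\]
So $(v_j)$ is sparse. A subsequential limit is at least $n/2+\eps$ at $(0,1)$,
contrary to Lemma~\ref{lem:sparse}.
\end{proof}

We shall use the dual form of this inequality. For a probability vector $\pi$,
write $H(\pi)=\sum_Q\pi_Q\log(1/\pi_Q)$.

\begin{lemma}[Entropy of one descent]\label{lem:entropy}
Given $0<\eps\le\frac12$, there is $R$ such that the following holds for all
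sufficiently small $\eta$. Let $u$ be a solution in $D$, continuous on
$\overline D$, and put $\omega=\max_{\overline D}u-u(0,1)$. Then there are points
$z_Q\in Q$ and a probability vector $(\pi_Q)_{Q\in\calQ}$ such that
\[
\sum_Q\pi_Qu(z_Q)\ge u(0,1)-\eps\omega,
\qquad
H(\pi)\ge\Bigl(\frac n2-\eps\Bigr)N .
\]
\end{lemma}

\begin{proof}
Take $R$ from Proposition~\ref{prop:half}, with $\Lambda=n/\eps+n$ and with
$\eps/2$ in place of $\eps$. If $\omega=0$, then $u$ is constant and the uniform
vector works. Otherwise normalize so that $u(0,1)=0$ and $\omega=1$. Let $z_Q$
maximize $u$ on $Q$, and put $a_Q=u(z_Q)$.

For $0\le\lambda\le n/\eps$, the solution $v=\lambda u+n/2+\eps$ is at most
$\Lambda$ and violates the conclusion of Proposition~\ref{prop:half}. Hence
\[
Z(\lambda):=\sum_Qe^{N\lambda a_Q}\ge Me^{-(n/2+\eps)N}.
\]
Put $\pi_Q^\lambda=e^{N\lambda a_Q}/Z(\lambda)$ and
$m(\lambda)=\sum_Q\pi^\lambda_Qa_Q$. Then
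\begin{equation}\label{eq:gibbs}
H(\pi^\lambda)=\log Z(\lambda)-N\lambda m(\lambda)
\ge\log M-\Bigl(\frac n2+\eps\Bigr)N-N\lambda m(\lambda).
\end{equation}
Since $H(\pi^\lambda)\le\log M$, it follows that $\lambda m(\lambda)\ge-n$.

Choose the least $\lambda\in[0,n/\eps]$ with $m(\lambda)\ge0$, or
$\lambda=n/\eps$ if there is none. In either case $m(\lambda)\ge-\eps$ and
$\lambda m(\lambda)\le0$. As $\log M\ge nN$, the entropy bound follows from
\eqref{eq:gibbs}.
\end{proof}

\section{A random descent to the boundary}\label{sec:chain}

In this section we prove Theorem~\ref{thm:main}. Replacing $u$ by $-u$, we may
assume that $u$ is bounded above. A rotation carries an admissible equation to
another one. We may therefore assume that $0\in\Sigma$ and that, near $0$, the
domain lies above the graph of a $C^1$ function $\varphi$ with $\varphi(0)=0$
and $\nabla\varphi(0)=0$.

Fix $0<\eps\le1/32$ and take $R$ from Lemma~\ref{lem:entropy}. Define
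$t\in(0,1)$ by $(2R)^t=2$. Let $\eta$ be small enough for that lemma, and such that
$(2\eta)^t\le\frac14$. From now on $(x,y)$ denotes the point at height $y$ above
the graph point $(x,\varphi(x))$. For $z=(x,y)$, let $T_z$ be the composition of
the dilation by $y$ with the translation taking the origin to that graph point.
Thus $T_z(0,1)=z$.

Near $0$ we have $|\varphi(x)-\varphi(x')|\le\eta\|x-x'\|/(2R)$. Hence there is
$r_0>0$ such that the base of $\calO=P_{2r_0}$ corresponds to a subset of
$\Sigma$ and, for $z\in\calO$ and $(x',y')\in\overline D$,
\begin{equation}\label{eq:Tz}
T_z(x',y')=\bigl(x+yx',\,y(y'+e)\bigr)\in\Omega,\qquad |e|\le\eta/2,
\end{equation}
in the new coordinates. In particular, $u\circ T_z$ is a solution near
$\overline D$. Put $\omega(z)=\max_{\overline D}u\circ T_z-u(z)$. Harnack's
inequality gives $C_0\ge1$, independent of $R$ and $\eta$, such that
\begin{equation}\label{eq:whitney}
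\osc\bigl\{u(x',y'):\|x'-x\|\le2y,\ y/4\le y'\le2y\bigr\}\le C_0\,\omega(z)
\qquad(z\in\calO).
\end{equation}

We define a Markov chain $Z_k=(X_k,Y_k)$ in $\Hh$. From $z=(x,y)\in\calO$ it makes
one of three kinds of move.
\begin{enumerate}
\item With probability $3\eps$ it \emph{climbs} to a point where $u$ attains its
maximum on $T_z(\overline D)$.
\item With probability $q=\eps/((2n+2)C_0)$ each, it makes one of the $2n+2$
\emph{elementary moves}, to $(x,2y)$, $(x,y/2)$ or $(x\pm ye_i,y)$.
\item With the remaining probability, which is at least $1-4\eps$, it
\emph{descends}. It then goes to $T_z(z_Q)$ with conditional probability $\pi_Q$,
where $z_Q$ and $\pi$ are given by Lemma~\ref{lem:entropy} for $u\circ T_z$.
\end{enumerate}
Outside $\calO$ we keep the same probabilities and elementary moves. There a climb
stays put, and a descent goes to $(x+yx_Q,\eta y)$, where $(x_Q,\eta)$ is the
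centre of a uniformly chosen $Q$. These choices are fixed once for each $z$.
Only finitely many positions are possible at each time, so no question of
measurability arises. Let $\mathcal G_k$ be generated by the first $k$ moves, and
let $\tau$ be the exit time from $\calO$.

By \eqref{eq:whitney} and Lemma~\ref{lem:entropy}, the expected increment of $u$
from $z\in\calO$ is at least $(3\eps-\eps-\eps)\,\omega(z)$. Since $u$ is bounded
above,
\begin{equation}\label{eq:gain}
\E\sum_{k<\tau}\omega(Z_k)<\infty .
\end{equation}

Put $\sigma_k=2\eta$ if the move from $Z_k$ is a descent, and $\sigma_k=2R$
otherwise. These variables are independent and identically distributed, and
$\E\sigma_k^t\le\frac14+8\eps\le\frac12$. By \eqref{eq:Tz},
\begin{equation}\label{eq:steps}
\|X_{k+1}-X_k\|\le RY_k,\qquad \tfrac12\eta Y_k\le Y_{k+1}\le\sigma_kY_k .
\end{equation}
Set $S_{k,m}=\sum_{i\ge m}\sigma_k\cdots\sigma_{k+i-1}$, where an empty product
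is $1$. Then
\begin{equation}\label{eq:S}
\sum_{i\ge m}Y_{k+i}\le Y_kS_{k,m},\qquad \E S_{k,m}^t\le2^{1-m}.
\end{equation}
Thus $Z_k$ converges almost surely to a point $(X_\infty,0)$, and
$\|X_k-X_\infty\|\le RY_kS_{k,0}$. We start at $Z_0=(0,Y_0)$, with $Y_0$ so small
that the event $G=\{RY_0S_{0,0}<r_0\}$ has positive probability. On $G$ we have
$\tau=\infty$ and $\|X_\infty\|\le r_0$.

\begin{lemma}\label{lem:variation}
Almost surely on $G$, the limit point belongs to $\Var(u)$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eps$, $R$, $\eta$ and the aperture $A$.
Define
\[
\Theta(z)=\sum_{m\ge0}2^{-m}\,\E_z\bigl[\omega(Z_m);\,m<\tau\bigr],
\qquad
L_k=\min\{m\ge1:S_{k,m}\le1\}.
\]
The Markov property and \eqref{eq:gain} give $\E\sum_{k<\tau}\Theta(Z_k)<\infty$.
The variable $L_k$ is independent of $\mathcal G_k$, and
$\Pp(L_k>m)\le2^{1-m}$ by \eqref{eq:S}. Hence, almost surely on $G$,
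\begin{equation}\label{eq:summable}
\sum_kL_k^b\,\Theta(Z_k)<\infty\qquad\text{for every }b>0 .
\end{equation}

Fix such a path and $0<r\le Y_0$. Let $k=k(r)$ be the last time at which
\begin{equation}\label{eq:last}
\|X_k-X_\infty\|+\sqrt{rY_k}\ge r .
\end{equation}
It exists because \eqref{eq:last} holds at time $0$ and fails for large times. We
claim that
\begin{equation}\label{eq:near}
cY_k\le r\le CL_k^2Y_k,\qquad \|X_k-X_\infty\|\le Cr .
\end{equation}
The first and last inequalities follow from \eqref{eq:steps} and the failure of
\eqref{eq:last} at time $k+1$. For the middle one we may assume that
$h:=Y_k<r/4$. Then $\|X_k-X_\infty\|\ge r-\sqrt{rh}>\sqrt{rh}$, so there is a
first time $j>k$ with $\|X_j-X_k\|\ge\sqrt{rh}$. For $k<i<j$ we have
$\|X_i-X_\infty\|>r-2\sqrt{rh}$, and the failure of \eqref{eq:last} at time $i$
gives $Y_i<4h$. By \eqref{eq:steps} and \eqref{eq:S},
\[
\sqrt{rh}\le R\sum_{k\le i<j}Y_i\le R(4hL_k+h).
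\]
This proves \eqref{eq:near}.

Consider the box $B_r=\{\|x-X_\infty\|\le Ar,\ r/A\le y\le Ar\}$ and a point
$(x',y')\in B_r$. By \eqref{eq:near}, at most $C\log(2L_k)$ elementary moves lead
from $Z_k$ to a point $z''=(x'',y'')$ with $y'\le y''<2y'$ and
$\|x''-x'\|\le y''$. To see this, double the height until it is at least
$\max\{\|X_k-x'\|,Ar\}$. Then halve it repeatedly, using at most $n$ horizontal
moves after each halving to restore $\|x-x'\|\le y$. All these positions are
within $Cr$ of $(X_\infty,0)$, so they lie in $\calO$ when $r$ is small. Each move
has probability at least $q$, and therefore $\omega(z'')\le CL_k^C\Theta(Z_k)$.

By \eqref{eq:whitney}, the same bound holds for the oscillation of $u$ on the
cube of side $y'$ centred at $(x',y')$. A bounded number of such cubes cover the
connected set $B_r$. Hence
\[
\osc_{B_r}u\le CL_{k(r)}^C\,\Theta(Z_{k(r)})\qquad\text{for small }r.
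\]
By \eqref{eq:near}, a given $k$ equals $k(2^{-j})$ for at most $C\log(2L_k)$
values of $j$. Thus \eqref{eq:summable} shows that the sum of
$\osc_{B_{2^{-j}}}u$ over large $j$ is finite. Since $y$ is comparable to the
distance to the boundary and $A$ is arbitrary, \eqref{eq:variation} follows.
\end{proof}

\begin{lemma}\label{lem:dimension}
Put $s=(1-4\eps)(n/2-\eps)$. If a set $F\subset\R^n$ contains $X_\infty$ almost
surely on $G$, then
\[
\dim_HF\ge\frac{sN-C_1}{N+\log2},
\]
where $C_1$ depends only on $n$ and $R$.
\end{lemma}

\begin{proof}
Let $I_k=\log(1/\pi_Q)$ if the move from $Z_k$ is a descent to the cube $Q$, and
$I_k=0$ otherwise. Then $\E[I_k\mid\mathcal G_k]\ge sN$ and
$\E[I_k^2\mid\mathcal G_k]\le M$. The strong law for martingales gives
$\liminf_KK^{-1}\sum_{k<K}I_k\ge sN$ almost surely.

The sequence $(S_{k,0})$ is stationary and ergodic. By \eqref{eq:S} and Jensen's
inequality, $0\le\E\log S_{k,0}\le t^{-1}\log2=\log(2R)$. By the ergodic theorem,
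there are an event $G'\subset G$ of positive probability and an integer $K_0$ such
that, on $G'$,
\begin{equation}\label{eq:typical}
\sum_{k<K}\bigl(I_k-(n+1)\log(3RS_{k+1,0})\bigr)\ge K(sN-C_2)
\qquad(K\ge K_0).
\end{equation}
Here $C_2=(n+1)\log(6R^2)+1$.

Fix $\xi\in\R^n$ and put $\rho_k=1+\|X_k-\xi\|/Y_k$. The targets of a descent from
$Z_k$ have height at most $2\eta Y_k$, and each lies over its own cube in a grid
of side $\eta Y_k$. Since $\pi_Qe^{I_k}=1$ on the descent to $Q$,
\[
\E\bigl[e^{I_k}\rho_{k+1}^{-n-1}\mid\mathcal G_k\bigr]
\le1+C\sum_{l\in\mathbb Z^n}(1+\|l\|)^{-n-1}\le C_3,
\]
with $C_3$ depending only on $n$. Hence
$\E\prod_{k<K}e^{I_k}\rho_{k+1}^{-n-1}\le C_3^K$.

Put $r_K=Y_0(\eta/2)^K$, so that $r_K\le Y_k$ for $k\le K$. If
$\|X_\infty-\xi\|\le r_K$, then $\rho_k\le2+RS_{k,0}\le3RS_{k,0}$ for $k\le K$.
Markov's inequality and \eqref{eq:typical} now give
\[
\Pp\bigl(G'\cap\{\|X_\infty-\xi\|\le r_K\}\bigr)\le C_3^Ke^{-K(sN-C_2)}
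\qquad(K\ge K_0).
\]
The lemma follows from the mass distribution principle, with $C_1=C_2+\log C_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph map is locally bi-Lipschitz. By Lemmas~\ref{lem:variation}
and~\ref{lem:dimension},
\[
\dim_H(\Var(u)\cap\Sigma)\ge\frac{sN-C_1}{N+\log2}.
\]
Let $\eta\to0$ with $\eps$ and $R$ fixed, and then let $\eps\to0$.
\end{proof}

\section{A Moran construction}\label{sec:moran}

The notation of Sections~\ref{sec:half}--\ref{sec:chain} is no longer in force.
A \emph{profile} is a nondecreasing function $g\in C^2[0,T]$ with $g(0)=0$ and
$g'(T)>0$, such that
\begin{equation}\label{eq:W}
W(x,y)=\log y+g(|x|/y)
\end{equation}
is $C^2$ on the cone $\mathcal C=\{|x|\le Ty,\ y>0\}$. Note that
$z\cdot\nabla W=1$, so $\nabla W\ne0$.

\begin{proposition}\label{prop:moran}
Let $g$ be a profile and let $\kappa>1/(Tg'(T))$. There is $n_0=n_0(g,\kappa)$
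with the following property. If $n\ge n_0$ and an admissible equation satisfies
$\calL W<0$ on $\mathcal C$, then it has a bounded solution $u$ in $\Hh$ such that
\[
\dim_H\Bigl\{x:\lim_{y\to0}u(x,y)\text{ exists}\Bigr\}\le\kappa n .
\]
\end{proposition}

Choose $0<T'<T$ and $a$ such that
\begin{equation}\label{eq:a}
0<a<g(T)-g(T'),\qquad \log(T/T')<\kappa a .
\end{equation}
This is possible with $T'$ close to $T$.

We use the following theorem of Rogers \cite{Rog63}: for $n\ge9$ and $1<r<n$, a
ball of radius $r$ in $\R^n$ can be covered by at most $Cn^{5/2}r^n$ unit balls,
with $C$ absolute. For large $n$ it gives a finite set $\calD_0$ such that the
balls of radius $T'-T/n$ centred at its points cover $\{|x|\le T\}$, and
\begin{equation}\label{eq:rogers}
\#\calD_0\le C(T,T')\,n^{5/2}(T/T')^n .
\end{equation}
Projecting the centres, we may assume that $\calD_0\subset\{|x|\le T\}$. Put
\[
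\calD=\{0\}\cup\bigcup_{k\in\mathbb Z}e^{k/n}\calD_0 .
\]
Given $(x,y)\in\mathcal C$, approximate $x/y$ by a point of $\calD_0$ and choose
$k$ with $e^{k/n}\le y<e^{(k+1)/n}$. This produces $d\in\calD$ such that
\begin{equation}\label{eq:cover}
|d|\le Ty,\qquad |x-d|\le T'y .
\end{equation}
Define the compact sets
\[
E=\Bigl\{\sum_{i\ge1}d_i:d_i\in\calD,\ |d_i|\le Te^{-ia}\Bigr\},
\qquad
E_j=\Bigl\{\sum_{i=1}^jd_i:d_i\in\calD,\ |d_i|\le Te^{-ia}\Bigr\}\subset E,
\]
with $E_0=\{0\}$.

\begin{lemma}\label{lem:E}
If $n\ge n_0(g,\kappa)$, then $\dim_HE<\kappa n$.
\end{lemma}

\begin{proof}
Fix a large integer $J$. In a sum defining a point of $E$, discard the terms with
$i>J$ and those shorter than $e^{-Ja}$. This moves the point by $O(Je^{-Ja})$. At
most $J$ terms remain, and they are drawn from a set of
$M_J\le\#\calD_0\,(naJ+O(n))$ vectors. Their order does not affect the sum, so the
number of possible sums is at most
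\[
\binom{M_J+J}{J}\le\bigl(e(1+M_J/J)\bigr)^J .
\]
Letting $J\to\infty$ and using \eqref{eq:rogers}, we get
\[
\dim_HE\le\frac1a\log\bigl(e(1+na\,\#\calD_0)\bigr)
\le\frac na\log\frac T{T'}+O(\log n).
\]
Now apply \eqref{eq:a}.
\end{proof}

\begin{lemma}\label{lem:V}
Suppose that $\calL W<0$ on $\mathcal C$. There are a subsolution $0\le V\le1$ in
$\Hh$ and $y_1\in(0,1)$ such that $V(x,y_1)\ge\frac34$ for $|x|\le Ty_1$, and
$V(x,y)=0$ unless $y<1$ and $\dist(x,E)\le Ty$.
\end{lemma}

\begin{proof}
For $\gamma>0$, the quantity $\calL(e^{\gamma W})$ is a positive multiple of
\[
\calL W+\gamma p(p-1)f(\nabla W)\quad(p<\infty),
\qquad
\calL W+\gamma|\nabla W|^4\quad(p=\infty).
\]
In each case the two terms are homogeneous in $z$ of the same degree, and
$\mathcal C\cap\{y=1\}$ is compact. So we can fix $\gamma$ such that $e^{\gamma W}$
is a supersolution in the interior of $\mathcal C$.

Say that a pair $(j,\xi)$, with $j\ge0$ and $\xi\in E_j$, is \emph{present} at
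$z=(x,y)$ if $|x-\xi|\le Ty$. Its \emph{value} there is $ja+W(x-\xi,y)$. Let
$\Psi(z)$ be the infimum of $0$ and the values of all pairs present at $z$. A
nonpositive value requires $y\le e^{-ja}$, so locally only finitely many $j$
matter. Since each $E_j$ is compact, the infimum is attained and $\Psi$ is lower
semicontinuous.

A pair whose value at $z$ equals $\Psi(z)$ satisfies $|x-\xi|<Ty$. Indeed, suppose
that $|x-\xi|=Ty$. Then $ja+\log y+g(T)\le0$, so $y\le e^{-(j+1)a}$. Apply
\eqref{eq:cover} to $(x-\xi,y)$. The resulting $d$ satisfies $\xi+d\in E_{j+1}$, and
the pair $(j+1,\xi+d)$ has value at most
\[
(j+1)a+\log y+g(T')<ja+\log y+g(T),
\]
which contradicts minimality.

It follows that $\Psi$ is also upper semicontinuous. By compactness, each point
has a neighbourhood $U$ such that every pair which attains $\Psi$ somewhere in
$U$ is present throughout $U$. Thus in $U$ the continuous function
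$e^{\gamma\Psi}$ is an infimum of supersolutions, one of them the constant $1$.
Hence $V=1-e^{\gamma\Psi}$ is a subsolution with the stated support. Finally,
$V\ge1-y^\gamma e^{\gamma g(T)}$ on $\mathcal C$, which gives $y_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moran}]
Put $s=\kappa n$, so that $\mathcal H^s(E)=0$ by Lemma~\ref{lem:E}. For
$b\in\R^n$ and $r>0$, let $V_{b,r}(x,y)=V((x-b)/r,\,y/r)$. This subsolution
vanishes near infinity and near every boundary point outside $b+rE$. By the
comparison principle,
\begin{equation}\label{eq:disjoint}
V_{b,r}\le1-V_{b',r'}\qquad\text{whenever }(b+rE)\cap(b'+r'E)=\varnothing .
\end{equation}

We choose numbers $r_k$ and finite sets $A_k\subset\R^n$ inductively. Let $K_k$ be
the union of the sets $b+r_iE$ with $i<k$ and $b\in A_i$. It is compact and
$\mathcal H^s$-null, so it lies in an open set $G_k$ of $s$-dimensional Hausdorff
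content at most $2^{-k}$. Put $F_k=\{|x|\le k\}\setminus G_k$. Take $r_k\le1/k$ so
small that $F_k+r_kE$ misses $K_k$. Then take a finite set $A_k\subset F_k$ which
comes within $Tr_ky_1$ of every point of $F_k$. Call $V_{b,r_k}$, for $b\in A_k$, a
function of stage $k$.

In the box $(-j,j)^n\times(1/j,j)$, solve the Dirichlet problem whose data are the
maximum of $0$ and the functions of even stage at most $j$. The solution lies in
$[0,1]$ and above each of these functions. By \eqref{eq:disjoint} it lies below
$1-V'$ for every function $V'$ of odd stage. A subsequential limit is a solution
$0\le u\le1$ in $\Hh$ such that, for $x\in F_k$,
\[
u(x,r_ky_1)\ge\tfrac34\quad(k\text{ even}),
\qquad
u(x,r_ky_1)\le\tfrac14\quad(k\text{ odd}).
\]
So $\lim_{y\to0}u(x,y)$ can exist only if $x$ belongs to infinitely many $G_k$.
The set of such $x$ is $\mathcal H^s$-null.
\end{proof}

\section{Proofs of the upper bounds}\label{sec:examples}

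It remains to find profiles for which $Tg'(T)$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $T=2$ and $0<\delta<\frac16$. Choose a smooth function $h$ on $[0,2]$ which
vanishes near $0$ and satisfies
\[
0\le h\le h(\delta)=1-2\delta,\qquad h'\le2/\delta,\qquad
h'<0\ \text{on }(\delta,2],\qquad h(2)\ge1-3\delta .
\]
Let $g$ be the profile with $g'=h$. Then $Tg'(T)\ge2-6\delta$. Fix $\delta$ so small
that $1/(2-6\delta)<\kappa:=\frac12+\eps$, and fix $n\ge n_0(g,\kappa)$.

For $p>2$, put $f_0(q)=|q'|^p+|q_{n+1}|^p$, where $q=(q',q_{n+1})$. At the point
with $y=1$ and $|x|=\tau$, we have $|\nabla_xW|=h(\tau)$ and $W_y=1-\tau h(\tau)$.
Direct computation gives
\begin{equation}\label{eq:orthotropic}
\frac{\dive Df_0(\nabla W)}{p(p-1)}
=h^{p-2}\Bigl(h'+\frac{n-1}{p-1}\,\frac h\tau\Bigr)
+|1-\tau h|^{p-2}\bigl(\tau^2h'+2\tau h-1\bigr).
\end{equation}
We claim that
\begin{equation}\label{eq:two-cases}
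h\ge|1-\tau h|\ \Longrightarrow\ h'<0,
\qquad
h\le|1-\tau h|\ \Longrightarrow\ \tau^2h'+2\tau h-1<0 .
\end{equation}
If $\tau\le\delta$, then $h<1-\tau h$ and $\tau^2h'+2\tau h\le4\delta<1$. If
$\tau>\delta$, then $h'<0$. In this range $\tau h-1<h$, because $\tau\le2$ and
$h<1$. So $h\le|1-\tau h|$ forces $\tau h\le1-h\le3\delta$, and then $2\tau h<1$.
This proves \eqref{eq:two-cases}.

The numbers $h$ and $|1-\tau h|$ never vanish together. By \eqref{eq:two-cases}
and continuity, both brackets in \eqref{eq:orthotropic} are negative for large
$p$ near the compact set where these numbers are equal. Away from that set, the
term with the larger base is negative and dominates the other uniformly as
$p\to\infty$. We can therefore fix $p$ such that \eqref{eq:orthotropic} is
negative on $[0,2]$.

For $\lambda>0$, the function $f=f_0+\lambda|q|^p$ defines an admissible equation.
If $\lambda$ is small, then $\calL W<0$ on $\mathcal C\cap\{y=1\}$, and hence on
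$\mathcal C$ by homogeneity. Proposition~\ref{prop:moran} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isotropic}]
Let $\theta=\arctan(|x|/y)$, and put
\[
\theta_0=\tfrac94-\arctan\tfrac94=1.097\ldots<\frac\pi2,
\qquad T=\tan\theta_0=1.952\ldots
\]
Define $t_0(\theta)\in[0,\frac94]$ by $t_0-\arctan t_0=\theta$, so that
$t_0^2t_0'=1+t_0^2$ for $\theta>0$. Let $\psi$ be a smooth function which vanishes
near $0$ and satisfies $0\le\psi'<1$. Put $t=\psi(t_0)$ and
\[
W=\log|z|+\int_0^\theta t(\vartheta)\,d\vartheta .
\]
This has the form \eqref{eq:W}, with a profile satisfying
$g'(\tau)=(\tau+t)/(1+\tau^2)$ for $\tau=\tan\theta$. As $\psi(\frac94)$ approaches
$\frac94$,
\[
Tg'(T)\longrightarrow\frac{T(T+9/4)}{1+T^2}=1.705\ldots>\frac1{0.59}.
\]
Fix $\psi$ such that $Tg'(T)>1/0.59$.

Since $|\nabla W|^2=(1+t^2)/|z|^2$, we have
\[
|z|^4\Delta_\infty W=t^2t'-(1+t^2).
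\]
From $t\le t_0$ we get $t^2t'/(1+t^2)\le\psi'(t_0)<1$. Thus
$\Delta_\infty W\le-c$ on $\mathcal C\cap\{|z|=1\}$, while
$|\nabla W|^2\Delta W\le Cn$ there, with $c$ and $C$ independent of $n$. The
$p$-Laplacian of $W$ is a positive multiple of
$|\nabla W|^2\Delta W+(p-2)\Delta_\infty W$. It is therefore negative on
$\mathcal C$ once $p$ exceeds a fixed multiple of $n$. Apply
Proposition~\ref{prop:moran} with $\kappa=0.59$.
\end{proof}

\begin{remark}
The two occurrences of the constant $\frac12$ have independent origins. In
Lemma~\ref{lem:sparse} it comes from the inequality $\beta\le n-\beta$. In
Theorem~\ref{thm:sharp} it comes from the limiting profile
$W=\log y+|x|/y$, for which $|W_y|\le|\nabla_xW|$ holds exactly when $|x|\le2y$.
\end{remark}

\begin{remark}
We do not determine the least dimension of a Fatou set for an individual pair
$(n,p)$, and Theorems~\ref{thm:sharp} and~\ref{thm:isotropic} concern large $n$
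only. For the $p$-Laplacian, the best constant valid for all $n$ and $p$ lies
between $0.5$ and $0.59$. Its exact value remains open.
\end{remark}

\end{document}
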